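\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ba}{{\bm\alpha}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

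\title{Sharp Quenched Revealment Bounds for\\ Adaptive Exploration of Dense Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm relabels the vertices of a random graph at random and then reads, adaptively, a fraction $\delta$ of the vertex pairs.
On average over the graph, each pair is read with probability $\delta$.
We ask whether this remains true once the graph is fixed, or whether the algorithm can steer itself towards a distinguished part of its input.
For general transitive symmetry groups, such steering is known to be possible.

We show that it is impossible in $G(n,p)$ when $\min\{p,1-p\}=n^{-o(1)}$ and $\delta=n^{-\eps}$.
Outside a superpolynomially small set of inputs, every copy of a fixed graph $H$ is read with conditional probability at most $\delta^{\nu^*(H)}n^{o(1)}$, where $\nu^*$ is the fractional matching number.
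For $\eps<1$, nonadaptive algorithms attain this exponent.

We deduce optimal bounds on the covariance of the output with any isomorphism invariant and on the probability of finding canonical vertices.
In particular, Yao's conjecture holds up to a factor $n^{o(1)}$ for monotone graph properties whose threshold lies in this range of $p$.
The proof is an induction over noise scales, driven by a higher-order form of the Schramm--Steif inequality.
\end{abstract}

\section{Introduction}
\paragraph{Background.}
The \emph{revealment} of a query algorithm is the largest probability with which it reads a given input bit.
The inequalities of O'Donnell, Saks, Schramm, and Servedio~\cite{OSSS} and of Schramm and Steif~\cite{SS} limit what an algorithm of small revealment can compute.
In both, the probability is \emph{annealed}: it is averaged over the input as well as over the coins of the algorithm.
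If a function of $N$ bits has a transitive symmetry group, then a random symmetry turns any algorithm making $\delta N$ queries into one of revealment at most $\delta$.

\smallskip
Without adaptivity, this is the whole story.
Galicza and Pete~\cite{GP} showed that a fixed set of $\delta N$ bits explains at most a fraction $\delta$ of the variance of a transitive function.
Adaptive algorithms can do far better.
Benjamini, Schramm, and Wilson~\cite{BSW} constructed balanced functions with revealment $N^{-1/2+o(1)}$, and balanced monotone transitive functions with revealment $N^{-1/3+o(1)}$.
Such an algorithm must read every pivotal bit, whatever its coins.
Its \emph{quenched} revealment, computed conditionally on the input, is therefore not small.

\smallskip
Graph properties have a much larger symmetry group, and it is a long-standing problem to turn this into lower bounds.
Yao~\cite{Yao} conjectured that every nontrivial monotone property of $n$-vertex graphs needs $\Omega(n^2)$ randomized queries.
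The bounds $\Omega(n^{4/3})$ of Hajnal~\cite{Haj} and $\Omega(n^{4/3}\log^{1/3}n)$ of Chakrabarti and Khot~\cite{CK} were recently improved to $\Omega(n^{3/2})$ by Sun and Wang~\cite{SW}.
On the random graph $G(n,p)$ at the threshold $p\le1/2$, Friedgut, Kahn, and Wigderson~\cite{FKW} proved the bound $\Omega(\min\{n/p,n^2/\log n\})$, and~\cite{OSSS} gives $\Omega(n^{4/3}p^{-1/3})$.
Both are weakest for dense graphs.
As observed in~\cite{OSSS}, at $p=1/2$ the exponent $4/3$ is all that transitivity can give.

\paragraph{Our contribution.}
We determine, up to a factor $n^{o(1)}$, how much adaptivity helps in a dense random graph.
Informally, the results for an algorithm making $\delta n^2=n^{2-\eps}$ queries are as follows.
\begin{enumerate}
\item After a random relabeling, its quenched revealment is at most $\delta n^{o(1)}$.
More generally, the conditional probability of reading a given bounded subgraph obeys the bound that is optimal for nonadaptive algorithms~(Theorem~\ref{thm:quenched}).
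\item Its output has covariance at most $\delta^{1/2}n^{o(1)}$ with every isomorphism invariant of unit variance~(Theorem~\ref{thm:cov}).
This matches the Galicza--Pete bound for nonadaptive queries.
\item It finds a canonical $m$-tuple of vertices with probability at most $\delta^mn^{o(1)}$~(Corollary~\ref{cor:canonical}), and it decides no graph property noticeably better than a constant guess~(Corollary~\ref{cor:query}).
\end{enumerate}
No monotonicity is assumed.
The last item gives the conjectured exponent $2$ in Yao's problem when the threshold is dense.
We do not prove Yao's conjecture for all thresholds.

\smallskip
The proof passes from annealed to quenched bounds in finitely many steps.
At each step, we condition on all but a random fraction $\eta$ of the edges, and we decrease $\eta$ by a small power of $n$.
Suppose that the algorithm is unlikely to touch many prescribed places at once under the current conditioning.
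A higher-order revealment inequality then shows that, at the next scale, its averaged behavior has negligible Fourier weight on graphs without a bounded vertex cover.
A function with such a spectrum is controlled by its conditional expectations given boundedly many rows of the adjacency matrix.
Conditioning on these rows leaves large classes of exchangeable vertices, and symmetry restores the hypothesis at the next scale.

\paragraph{Related work.}
Proposition~\ref{prop:SS} extends the argument of~\cite{SS}.
A first-order version in which the output is averaged over private randomness is stated by Rodionov~\cite[Lemma~A.3]{Rod}.
Girish, Tal, and Wu~\cite{GTW} used iterated martingale concentration along a decision tree to bound Fourier growth, and Lemma~\ref{lem:mart} is in the same spirit.
Proposition~\ref{prop:global} adapts the global hypercontractivity of Keevash, Lifshitz, Long, and Minzer~\cite{KLLM} to the overlapping rows of a graph.
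Its proof includes a moment estimate of the type introduced by Kim and Vu~\cite{KV}.

\paragraph{Outline.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:main} contains the statements.
Section~\ref{sec:moves} puts an algorithm in a normal form and records the consequence of symmetry that we need.
Sections~\ref{sec:SS} and~\ref{sec:global} establish the two analytic tools.
Section~\ref{sec:induction} carries out the induction and proves the main results.
Section~\ref{sec:discussion} lists questions that remain open.

\section{Preliminaries}\label{sec:prelim}
\subsection{The Query Model}
Let $V=\{1,\dots,n\}$.
We call every pair of vertices an \emph{edge}.
The input $\omega=(\omega_e)$ consists of independent Bernoulli$(p)$ bits indexed by the edges.
An \emph{algorithm} is a randomized decision tree that queries these bits, and $A$ denotes the set of edges it queries.
It is \emph{symmetric} if it begins by relabeling $V$ uniformly at random.
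A function of $\omega$ is \emph{invariant} if it is unchanged by relabelings, and a \emph{graph property} is an invariant function with values in $\{0,1\}$.
We write $R(f)$ for the least number of queries that computes $f$ with error at most $1/3$ on every input.

Unless stated otherwise, $\eps\in(0,2)$ is fixed and
\begin{equation}\label{eq:standing}
\pi:=\min\{p,1-p\}=n^{-o(1)},\qquad\delta:=n^{-\eps},\qquad|A|=O(\delta n^2)\ \text{on every input}.
\end{equation}
All objects may depend on $n$, and $n$ may tend to infinity along a subsequence.
\emph{Bounded} means of size $O(1)$.

\subsection{Fourier Expansion and Moments}
We identify a set $F$ of edges with a graph, and $v(F)$ is the number of vertices it covers.
For $Z\subset V$, the graph $F-Z$ consists of the edges of $F$ disjoint from $Z$.
Let $\chi_F:=\prod_{e\in F}(\omega_e-p)/\sqrt{p(1-p)}$, and write $f=\sum_F\widehat f(F)\chi_F$.
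For $W\subset V$, define the \emph{cover cost}
\[
c_W(F):=\min\{|Z|+|F-Z|\colon Z\subset V\setminus W\}.
\]

For a random variable $X$ and a deterministic $y>0$, we write $X\prec y$ if $\|X\|_k\le n^{o(1)}y$ for every fixed $k$.
Such bounds are uniform over any parameters that are allowed to vary arbitrarily with $n$, since we may take the worst choice for each $n$.
The relation is preserved by conditional expectations, by factors $\pi^{-O(1)}$, and by maxima of $n^{O(1)}$ variables, and bounds of this form may be multiplied.
If $|X|\le1$ and $y\ge n^{-O(1)}$, then $X\prec y$ holds if and only if $\P(|X|>n^\zeta y)=n^{-\omega(1)}$ for every $\zeta>0$.

\subsection{Three Known Inequalities}
\paragraph{Hypercontractivity.}
If $f$ has degree at most $b$ and $k\ge2$, then
\begin{equation}\label{eq:hyper}
\|f\|_k\le(k/\pi)^{b/2}\|f\|_2;
\end{equation}
see~\cite[Theorem~10.21]{OD}.
By Minkowski's inequality, the same holds for functions with values in a Hilbert space.

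\paragraph{The generalized H\"older inequality.}
On a finite product space, let $f_j\ge0$ depend only on the coordinates in a set $I_j$, and let $x_j>0$.
Then
\begin{equation}\label{eq:finner}
\int\prod_jf_j^{x_j}\le\prod_j\Bigl(\int f_j\Bigr)^{x_j},
\end{equation}
where $f_j$ on the right is integrated over its own coordinates.
This holds for products of probability measures if $\sum_{j\colon i\in I_j}x_j\le1$ for each $i$, and for counting measure if these sums are all at least one~\cite{Fin,Fri}.

\paragraph{A martingale inequality.}
Let $M$ be the final value of a finite martingale started at zero, with increments $\Delta_t$, and let $\cV:=\sum_t(\Delta_t^2+\E[\Delta_t^2\mid\cF_{t-1}])$.
Bercu and Touati~\cite[Theorem~2.1]{BT} proved that
\begin{equation}\label{eq:BT}
\P(|M|\ge x,\ \cV\le y)\le2\exp\bigl(-x^2/(2y)\bigr)\qquad(x,y>0).
\end{equation}

\section{Main Results}\label{sec:main}
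\subsection*{Quenched Revealment}
The \emph{fractional matching number} $\nu^*(H)$ is the largest total weight of nonnegative edge weights whose sum at each vertex is at most one.

\begin{thm}\label{thm:quenched}
Assume~\eqref{eq:standing}.
For every symmetric algorithm and every fixed graph $H$,
\[
\max_S\,\P(S\subset A\mid\omega)\prec\delta^{\nu^*(H)},
\]
where $S$ ranges over the copies of $H$ in the complete graph on $V$.
In particular, $\max_e\P(e\in A\mid\omega)\prec\delta$.
\end{thm}

\begin{rem}
The exponent is optimal for every $H$ and every $\eps<1$.
Choose random sets $V_y$ of size $\lceil\delta^yn\rceil$ for $y\in\{0,1/2,1\}$, and query all edges between $V_y$ and $V_{y'}$ whenever $y+y'\ge1$.
By duality, $H$ has a fractional vertex cover of weight $\nu^*(H)$ with values in $\{0,1/2,1\}$.
Hence each copy of $H$ is queried with probability $\Omega(\delta^{\nu^*(H)})$.
\end{rem}

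\subsection*{Correlation with Invariants}
\begin{thm}\label{thm:cov}
Assume~\eqref{eq:standing}, and let $g\in[0,1]$ be the output of any algorithm.
Then every invariant function $f$ satisfies
\[
\Cov(f,g)^2\le\delta\,n^{o(1)}\Var(f).
\]
\end{thm}
This is also optimal: at $p=1/2$, take $f=\sum_e\omega_e$ and let $g$ be the majority of $\delta n^2$ fixed bits.

\subsection*{Search and Decision Problems}
\begin{cor}\label{cor:canonical}
Assume~\eqref{eq:standing} with $\eps<1$, and fix $m$.
Let $\cK(\omega)$ be a set of at most $K$ tuples of $m$ distinct vertices, defined in a way that commutes with relabeling.
Then any algorithm outputs a member of $\cK(\omega)$ with probability at most $K\delta^mn^{o(1)}$.
\end{cor}

\begin{cor}\label{cor:query}
For every $\eps\in(0,2)$ there is $a>0$ such that the following hold for all large $n$ and all $p\in[n^{-a},1-n^{-a}]$.
\begin{enumerate}
\item An algorithm making at most $n^{2-\eps}$ queries in expectation on $G(n,p)$ errs on any graph property $f$ with probability at least $\min\{\P(f=0),\P(f=1)\}-n^{-a}$.
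\item If a graph property $f$ has probability $1/2$ in $G(n,p)$, then $R(f)>n^{2-\eps}$.
\end{enumerate}
\end{cor}

\section{Moves and Environments}\label{sec:moves}
From now on, we fix a symmetric algorithm satisfying~\eqref{eq:standing} and a constant $\beta\in(0,\eps/2]$.
Set
\[
\varphi:=n^{-\beta}\quad\text{and}\quad\gamma:=\delta/\varphi\le\varphi.
\]

\subsection{A Normal Form}
We simulate the algorithm by a sequence of \emph{moves}.
A move is either an edge, which reveals that edge, or a vertex, which reveals all edges at that vertex that are not yet revealed.
A query $e$ is handled as follows.
\begin{itemize}
\item If $e$ is already revealed, no move is made.
\item Otherwise, if an endpoint of $e$ lies in at least $\varphi n$ edges that have been played as moves, we play that endpoint. A fair coin breaks a tie.
\item Otherwise, we play $e$.
\end{itemize}
No move is played twice.
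In every run,
\begin{equation}\label{eq:budget}
\text{each vertex lies in at most $2\varphi n$ played edges, and $O(\gamma n)$ vertices are played.}
\end{equation}
An \emph{outcome} is a function of the run with values in $[0,1]$, and we identify events with their indicators.
An outcome \emph{avoids} $W\subset V$ if its value is determined by the run stopped just before the first move that is a vertex of $W$.
At that moment, the identity of the next move is known.

\subsection{Environments}
To describe partial conditioning on the input, we let the answers follow instructions.

\begin{df}[Environment]
An \emph{environment} $Y$ assigns to each edge one of the following instructions:
\begin{itemize}
\item a bit $b$, meaning that the answer is $b$;
\item the symbol $*$, meaning that the answer is a fresh Bernoulli$(p)$ bit;
\item a pair $(z,b)$ with $z$ an endpoint, meaning that the answer is $b$ if the edge is revealed by the move $z$, and a fresh Bernoulli$(p)$ bit otherwise.
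\end{itemize}
We write $\E^Y$ for the expectation over a run in $Y$.
\end{df}

\begin{df}[Marking]
A \emph{marking} is a bounded set $C\subset V$ together with a \emph{rate} $\rho_z\in[0,1]$ for each $z\in C$.
For $\eta\in[0,1]$, let $\cL(C,\eta)$ be the law of the environment with the following independent instructions, where each $b$ is Bernoulli$(p)$.
\begin{itemize}
\item An edge inside $C$ receives $*$.
\item An edge $zy$ with $z\in C$ and $y\notin C$ receives $(z,b)$ with probability $\rho_z$, and $b$ otherwise.
\item An edge disjoint from $C$ receives $*$ with probability $\eta$, and $b$ otherwise.
\end{itemize}
For an outcome $g$, let $[g]_{C,\eta}$ be the random variable $\E^Yg$ with $Y\sim\cL(C,\eta)$.
For a bounded set $Q$ disjoint from $C$, the marking $C+Q$ adds the vertices of $Q$ with rate zero.
\end{df}
Thus $[g]_{\emptyset,1}=\E g$ and $[g]_{\emptyset,0}=\E[g\mid\omega]$.

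Each edge is answered at most once, which has two consequences.
First, averaging over the bit $b$ of an instruction has the same effect as replacing the instruction by $*$.
Second, replacing an arbitrary rule for answering one edge by $*$ multiplies the expectation of an outcome by at least $\pi$.

We call $Y$ a \emph{coarsening} of $Y'\sim\cL(C,\eta)$ if, outside a fixed bounded set of edges, $Y$ is obtained from $Y'$ by writing $*$ on a set of edges chosen independently of the bits $b$.
Any answering rule is allowed on the exceptional edges.
The two observations and Jensen's inequality give
\begin{equation}\label{eq:coarse}
\|\E^Yg\|_k\le\pi^{-O(1)}\|\E^{Y'}g\|_k.
\end{equation}

\subsection{Exchanging a Vertex}
The next lemma is the only place where the induction uses symmetry.
\begin{lem}\label{lem:exchange}
Let $C$ be a marking, let $B\supset C$ be bounded, and let $w\notin B$.
Let $(g_z)_{z\notin B}$ be outcomes such that every relabeling that fixes $B$ pointwise and sends $z$ to $z'$ also sends $g_z$ to $g_{z'}$.
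Then, for every fixed $k$,
\[
\|[g_w]_{C,1}\|_k\le n^{o(1)}\Bigl\|\Bigl[\frac1n\sum_{z\notin B}g_z\Bigr]_{C,1}\Bigr\|_k+n^{-\omega(1)}.
\]
\end{lem}
\begin{proof}
The \emph{type} of a vertex outside $B$ is the list of instructions on its edges to $C$.
For each $z\in C$, fix a most likely one of the two forms $b$ and $(z,b)$, and call a type \emph{common} if it uses only these forms.
Replacing the instructions between $w$ and $C$ by $*$ is the same as averaging over the type of $w$, conditioned to be common.
Therefore
\[
\|[g_w]_{C,1}\|_k\le(2/\pi)^{|C|}\,\bigl\|[g_w]_{C,1}\1_{\{w\text{ has a common type}\}}\bigr\|_k.
\]
Each common type has probability at least $q:=(\pi/2)^{|C|}=n^{-o(1)}$.
By the Chernoff bound, except with probability $n^{-\omega(1)}$, each is shared by at least $qn/2$ vertices outside $B$.
If $z$ and $w$ have the same type, then transposing them preserves the environment, so $[g_z]_{C,1}=[g_w]_{C,1}$.
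Summing over these $z$ proves the lemma.
\end{proof}

\section{A Higher-Order Revealment Inequality}\label{sec:SS}
Fix a set $J$ of \emph{free} edges, and fix instructions on all other edges.
The free edges carry independent Bernoulli$(p)$ bits.
For an outcome $g$, let $\bar g$ be its conditional expectation given these bits.

It is useful to generate the run in a second way.
For a move $\alpha$, let $E_\alpha$ be the set of free edges at $\alpha$ if $\alpha$ is a vertex, and $\{\alpha\}\cap J$ if it is an edge.
Let $X^\alpha\in\{0,1\}^{E_\alpha}$ be independent Bernoulli$(p)$ vectors.
A free edge $e$ revealed by $\alpha$ receives the answer $X^\alpha_e$, and edges that are never revealed receive independent bits.
This does not change the joint law of the run and the free bits.
For a tuple $\ba=(\alpha_1,\dots,\alpha_r)$ of distinct moves, put $X^\ba:=(X^{\alpha_1},\dots,X^{\alpha_r})$ and
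\[
\lambda_\ba:=\P(\alpha_1,\dots,\alpha_r\text{ are played in this order}\mid X^\ba).
\]
Write $\ba\sim S$ if $S$ meets every $E_{\alpha_j}$.

\begin{prop}\label{prop:SS}
Fix $r\ge1$, let $1\le K\le4n^2$, and let $g$ avoid $W$.
Given numbers $\Lambda_\ba\ge0$, let $\cG$ be the event that $\lambda_\ba\le\Lambda_\ba$ for all $r$-tuples $\ba$, and set $\theta:=\P(\cG^c)^{1/2}$.
Then
\[
\sum_{\substack{S\subset J,\ |S|\le K\\ c_W(S)>r}}\widehat{\bar g}(S)^2
\le O\bigl(K\log^{2r}n\bigr)\max_{|S|\le K}\sum_{\ba\sim S}\Lambda_\ba+n^{O(1)}\theta+n^{-\omega(1)}.
\]
The implicit constants and rate depend only on $r$.
\end{prop}

\subsection{Sums over Adaptively Chosen Moves}
\begin{lem}\label{lem:mart}
Fix $r\ge0$ and let $L\ge9$.
For each $r$-tuple $\ba$, let $\Psi_\ba(X^\ba)$ have mean zero in each argument separately.
For a run stopped at any stopping time, put
\[
M:=\sum_{\ba\text{ played}}\Psi_\ba(X^\ba),\qquad
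\Sigma:=\sum_{\ba\text{ played}}\ \sum_{I\subset\{1,\dots,r\}}\E_I\Psi_\ba^2,
\]
where the tuples are played in order and $\E_I$ integrates out the arguments with indices in $I$.
Then
\[
\E M^2\le\sum_\ba\|\Psi_\ba\|_2^2
\quad\text{and}\quad
\E(M^2-L^r\Sigma)_+\le O\bigl(L^re^{-L/18}\bigr)\sum_\ba\|\Psi_\ba\|_2^2.
\]
\end{lem}
\begin{proof}
We first show that every martingale as in~\eqref{eq:BT} satisfies
\begin{equation}\label{eq:goodlambda}
\E(M^2-L\cV)_+\le72e^{-L/18}\,\E M^2.
\end{equation}
Let $M^*$ be its maximal absolute value.
On the event $\{|M|>x,\ L\cV\le x^2\}$, all increments are at most $x/3$ in absolute value.
Hence, after the martingale first leaves $[-x/3,x/3]$, it must still move by more than $x/3$.
By~\eqref{eq:BT}, this event has probability at most $2e^{-L/18}\P(M^*>x/3)$.
Integrating against $2x\,dx$ and applying Doob's inequality gives~\eqref{eq:goodlambda}.

We now induct on $r$, the case $r=0$ being trivial.
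Let $M_\alpha(x)$ and $\Sigma_\alpha(x)$ be the sums of order $r-1$ with kernels $\Psi_{(\cdot,\alpha)}(\cdot,x)$, for the run that is also stopped just before $\alpha$ is played.
They are independent of $X^\alpha$, and
\[
M=\sum_{\alpha\text{ played}}M_\alpha(X^\alpha).
\]
This is a martingale sum in the filtration that discloses all of $X^\alpha$ when $\alpha$ is played.
Orthogonality of increments gives $\E M^2\le\sum_\alpha\E M_\alpha(X^\alpha)^2$, and the first bound follows.
With $\mu$ the law of $X^\alpha$, we also have
\[
\cV=\sum_{\alpha\text{ played}}\Bigl(M_\alpha(X^\alpha)^2+\int M_\alpha^2\,d\mu\Bigr),\qquad
\Sigma=\sum_{\alpha\text{ played}}\Bigl(\Sigma_\alpha(X^\alpha)+\int\Sigma_\alpha\,d\mu\Bigr).
\]
Consequently,
\[
\E(M^2-L^r\Sigma)_+\le\E(M^2-L\cV)_++2L\sum_\alpha\int\E\bigl(M_\alpha(x)^2-L^{r-1}\Sigma_\alpha(x)\bigr)_+\,d\mu(x).
\]
The second bound follows from~\eqref{eq:goodlambda} and the induction hypothesis.
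\end{proof}

\subsection{Proof of Proposition~\ref{prop:SS}}
\begin{proof}[Proof of Proposition~\ref{prop:SS}]
Let $\cS$ be the family of sets in the sum, and let $h=\sum_{S\in\cS}a_S\chi_S$ with $\sum a_S^2=1$.
By duality, it is enough to bound $\E[gh]^2$.
Let $\cF_t$ be generated by the private randomness, including the fresh bits for edges outside $J$, and by the answers to the first $t$ moves.
Stop after move $t$ if the run has ended, if the next move is a vertex of $W$, or if $\P(\cG^c\mid\cF_t)>\theta$.
Call this time $\tau$.
By the maximal inequality, the third reason applies with probability at most $\theta$.
In the other cases $g$ is already determined.
Hence
\begin{equation}\label{eq:dual}
\E[gh]^2\le2\|\E[h\mid\cF_\tau]\|_2^2+2\theta.
\end{equation}

\noindent\emph{Step~1: Stopping each monomial at its $(r+1)$st touch.}
A move \emph{touches} $S$ if it reveals an edge of $S$.
Since $c_W(S)>r$, a set $S\in\cS$ that is fully revealed by time $\tau$ is touched more than $r$ times.
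Let $h_{t,d}$ be the sum of $a_S\chi_S$ over those $S\in\cS$ whose $(r+1)$st touch occurs at move $t\le\tau$ and leaves exactly $d$ edges of $S$ unrevealed.
This collection of sets is $\cF_{t-1}$-measurable, and
\[
\E[h\mid\cF_\tau]=\sum_{0\le d\le K-1}\E\Bigl[\sum_th_{t,d}\Bigm|\cF_\tau\Bigr].
\]
Let $s<t$ and condition on $\cF_{t-1}$.
As a polynomial in the unrevealed bits, $h_{s,d}$ has degree at most $d$, whereas each monomial of $h_{t,d}$ has degree greater than $d$.
They are therefore orthogonal, so
\[
\|\E[h\mid\cF_\tau]\|_2^2\le K\sum_{t,d}\E h_{t,d}^2.
\]
For a set $S'$ first touched at a move $t\le\tau$, define
\[
\Theta_{S'}:=\sum_Da_{S'\cup D}\chi_D,
\]
where $D$ ranges over the sets that are fully revealed by time $t-1$ and are touched exactly $r$ times.
Put $\Theta_{S'}:=0$ if there is no such $t$.
Parseval's identity, applied conditionally on $\cF_{t-1}$, turns the last bound into
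\begin{equation}\label{eq:flux}
\|\E[h\mid\cF_\tau]\|_2^2\le K\sum_{S'}\E\Theta_{S'}^2.
\end{equation}

\noindent\emph{Step~2: Independent blocks.}
For $S\in\cS$ and an $r$-tuple $\ba$, put $D_j:=(S\cap E_{\alpha_j})\setminus\bigcup_{i<j}E_{\alpha_i}$.
Define
\[
\Psi_{S',\ba}:=\sum_Sa_S\prod_{j=1}^r\chi_{D_j}(X^{\alpha_j}),
\]
summing over those $S$ for which every $D_j$ is nonempty and $S\setminus\bigcup_jD_j=S'$.
These kernels have mean zero in each argument, and
\begin{equation}\label{eq:kernels}
\sum_{S'}\|\Psi_{S',\ba}\|_2^2\le\sum_{S\colon\ba\sim S}a_S^2,
\qquad\sum_{S',\ba}\|\Psi_{S',\ba}\|_2^2\le(3K)^r.
\end{equation}
Let $M_{S'}$ and $\Sigma_{S'}$ be the sums of Lemma~\ref{lem:mart} for these kernels, with the run stopped at $\tau$ or just before $S'$ is touched, whichever comes first.

Suppose that $S'$ is first touched at move $t\le\tau$.
Given $\cF_{t-1}$, the coordinates of the $X^\alpha$ that were not used as answers are still independent Bernoulli$(p)$ bits.
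A monomial of $M_{S'}$ thus has nonzero conditional mean exactly when each $D_j$ was revealed by $\alpha_j$.
It follows that $\Theta_{S'}=\E[M_{S'}\mid\cF_{t-1}]$.
Since $\P(\cG^c\mid\cF_{t-1})\le\theta$ for $t\le\tau$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:good}
\E\Theta_{S'}^2\le2\E[M_{S'}^2\1_\cG]+2\theta\,\E M_{S'}^2.
\end{equation}

\noindent\emph{Step~3: Using the joint revealments.}
For any $\ba$ and $I$, conditioning on $X^\ba$ shows that
\[
\E\bigl[\1_\cG\1_{\{\ba\text{ played}\}}\E_I\Psi_{S',\ba}^2\bigr]
\le\E\bigl[\lambda_\ba\1_{\{\lambda_\ba\le\Lambda_\ba\}}\E_I\Psi_{S',\ba}^2\bigr]
\le\Lambda_\ba\|\Psi_{S',\ba}\|_2^2.
\]
By~\eqref{eq:kernels}, we obtain $\sum_{S'}\E[\Sigma_{S'}\1_\cG]\le2^r\max_{S\in\cS}\sum_{\ba\sim S}\Lambda_\ba$.
Now apply Lemma~\ref{lem:mart} with $L=\log^2n$ to both terms of~\eqref{eq:good}, and substitute into~\eqref{eq:flux} and~\eqref{eq:dual}.
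\end{proof}

\section{Functions with Bounded Cover Cost}\label{sec:global}
Here we consider functions of independent Bernoulli$(p)$ bits on the edges of a complete graph with at most $n$ vertices.
They may also depend on an independent auxiliary variable.
Fourier coefficients are taken with this variable fixed, and norms average over it.
Let $\sE_Q$ denote the conditional expectation given the auxiliary variable and the bits on all edges meeting $Q$.

\begin{prop}\label{prop:global}
Let $0\le g\le1$, let $W$ be a set of vertices, and let $\lambda\ge n^{-O(1)}$.
Assume the following.
\begin{itemize}
\item[(a)] For every $D$ there is $r$ such that $\E\sum_{c_W(F)>r}\widehat g(F)^2=O(n^{-D})$.
\item[(b)] $\sE_Qg\prec\lambda$ for all bounded sets $Q$ disjoint from $W$.
\end{itemize}
Then $g\prec\lambda$.
\end{prop}

\subsection{An Approximate Projection}
Fix integers $r,b\ge1$, and let $u\in(0,1/2]$.
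Let $U$ be a set of vertices, and let $Z\subset U\setminus W$ with $|Z|\le r$.
Call a graph $F$ \emph{$Z$-regular} if both of the following hold.
\begin{itemize}
\item The graph $F-Z$ has at most $b$ edges, none of which meets $U$.
\item Each $z\in Z$ has more than $b+r$ neighbors in $F$ outside $U$.
\end{itemize}
In this case $Z$ is the set of vertices of degree greater than $b+r$ in $F$, so it is determined by $F$.
Define
\[
f_Z:=\sum_{F\ Z\text{-regular}}u^{-|Z|}(1-u)^{-v(F-Z)}\widehat f(F)\chi_F,\qquad P_Uf:=\sum_Zf_Z.
\]

\begin{lem}\label{lem:PU}
If $\sE_Qf^2\prec\sigma^2$ for all $Q$ disjoint from $W$ with $|Q|\le r$, then $P_Uf\prec u^{-r}\sigma$, uniformly in $U$.
\end{lem}
\begin{proof}
\emph{Step~1: A square function.}
For $z\in U$, call the set of edges from $z$ to the complement of $U$ the \emph{block} of $z$.
The function $f_Z$ has mean zero in this block if $z\in Z$, and does not depend on it otherwise.
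So, for even $k$, the expectation $\E\prod_{i=1}^kf_{Z_i}$ vanishes unless every vertex of $\bigcup_iZ_i$ lies in at least two of the sets.
For each of the boundedly many intersection patterns, apply~\eqref{eq:finner} to the sum over vertex labels, with counting measure and all exponents $1/2$.
This yields
\[
\E(P_Uf)^k\le O(1)\,\E\Bigl(\sum_Zf_Z^2\Bigr)^{k/2}.
\]
Put $\xi_Z:=\sE_Zf_Z^2$ and $\Xi:=\sum_Z\xi_Z$.
Given the edges meeting $Z$, the function $f_Z$ has degree at most $b$.
By~\eqref{eq:hyper}, we have $\max_Zf_Z^2/\xi_Z\prec1$, with the convention $0/0=0$.
It remains to prove that $\Xi\prec u^{-2r}\sigma^2$.

\smallskip
\noindent\emph{Step~2: Conditional sums.}
Let $Q\subset U\setminus W$ with $|Q|\le r$.
Let $\Pi_Q$ be the projection onto graphs having more than $b+r$ edges in the block of each $z\in Q$.
For $Z\supset Q$, the other conditions in the definition of $f_Z$, and its weights, depend only on $F-Q$.
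Moreover, distinct sets $Z\supset Q$ select disjoint families of graphs $F-Q$.
Parseval's identity in the edges disjoint from $Q$ gives
\[
\Xi_Q:=\sum_{Z\supset Q}\sE_Qf_Z^2\le O(u^{-2r})\,\sE_Q(\Pi_Qf)^2.
\]
Regard $f$ as a function of the edges meeting $Q$, with values in the $L^2$ space of the other edges.
By~\eqref{eq:hyper}, the projection onto degrees at most $b+r$ in one block has norm $\pi^{-O(1)}$ on $L^k$ for such functions.
The same is then true of $\Pi_Q$, and so $\max_Q\Xi_Q\prec u^{-2r}\sigma^2$.

\smallskip
\noindent\emph{Step~3: Moments of $\Xi$.}
Let $Z'$ be a bounded set.
Only boundedly many edges meet both $Z$ and $Z'$ without meeting $Z\cap Z'$.
As $\xi_Z\ge0$ depends only on edges meeting $Z$, we have $\sE_{Z'}\xi_Z\le\pi^{-O(1)}\sE_{Z\cap Z'}\xi_Z$.
Hence $\sE_{Z'}\Xi\le\pi^{-O(1)}\max_Q\Xi_Q$.
Expand $k-1$ factors of $\Xi^k$, and use this bound with $Z'=Z_1\cup\dots\cup Z_{k-1}$.
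We get
\[
\E\,\Xi^k\le\pi^{-O(1)}\E\Bigl[\Xi^{k-1}\max_Q\Xi_Q\Bigr],
\]
and H\"older's inequality finishes the proof.
\end{proof}

Let $P^{(b)}$ be the average of $P_U$ over a random set $U$ containing each vertex independently with probability $u$.
It multiplies each $\chi_F$ by a number $m_b(F)$.
If $F$ is $Z$-regular for some $U$, then $m_b(F)$ is the probability of the second regularity condition, given that $Z\subset U$ and that $F-Z$ does not meet $U$.
Otherwise $m_b(F)=0$.
In particular, $0\le m_b\le1$.

Suppose that $|Z|\le r$, $Z\cap W=\emptyset$, and $|F-Z|\le b$, and that every $z\in Z$ has degree at least $\ell(b+r+1)+r$.
Forming $b+r+1$ disjoint groups of $\ell$ neighbors of $z$ outside $Z$, we see that
\begin{equation}\label{eq:mult}
m_b(F)\ge1-r(b+r+1)u^\ell.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:global}}
\begin{proof}[Proof of Proposition~\ref{prop:global}]
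We show that $g\prec\Lambda$, with $\Lambda\ge\lambda$, implies $g\prec\sigma:=\sqrt{\lambda\Lambda}$.
For $\lambda\le1$, starting from $\Lambda=1$, this gives $g\prec\lambda^{1-2^{-s}}$ for every fixed $s$, and hence the result.
By~(b) and $g\prec\Lambda$, we have $\sE_Qg^2\prec\sigma^2$ for bounded $Q$ disjoint from $W$.

Fix $\zeta,D>0$, and take $r$ from~(a).
Set $u:=n^{-\zeta/(r(r+1))}$, and choose a constant $\ell$ with $u^\ell\le n^{-D}$.
Define
\[
b_0:=r,\qquad d_j:=\ell(b_j+r+1)+r,\qquad b_{j+1}:=r+rd_j,
\]
and put $g_0:=g$ and $g_{j+1}:=g_j-P^{(b_j)}g_j$.
Applying Lemma~\ref{lem:PU} and Minkowski's inequality $r+1$ times gives
\[
g-g_{r+1}\prec u^{-r(r+1)}\sigma=n^\zeta\sigma.
\]
Let $c_W(F)\le r$, with minimizing set $Z_0$, and let $Z_{j+1}$ consist of the vertices of $Z_0$ of degree at least $d_j$.
Then $|F-Z_j|\le b_j$.
These sets decrease, so $Z_j=Z_{j+1}$ for some $j\le r$.
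For this $j$, the bound~\eqref{eq:mult} gives $m_{b_j}(F)\ge1-O(n^{-D})$.
Together with~(a), this shows that $\|g_{r+1}\|_2^2=O(n^{-D})$.
Therefore
\[
\P(g>n^{2\zeta}\sigma)\le n^{-\omega(1)}+O(n^{-D}\sigma^{-2}).
\]
As $\zeta$ and $D$ are arbitrary, $g\prec\sigma$.
\end{proof}

\section{Induction over Noise Scales}\label{sec:induction}
Set $\kappa:=\varphi^{-1/16}$ and $\eta_i:=\kappa^{-i}$.
We prove two families of statements together.

\paragraph{Statement $\mathbf A(\ell)$.}
Let $C$ be a marking, let $W$ be a bounded set disjoint from $C$, and let $g$ be an outcome avoiding $W$.
View $\bar g:=[g]_{C,0}$ as a function of the bits on the edges disjoint from $C$, with the other instructions as the auxiliary variable.
Then, for every $D$, there is $r$ such that
\[
\E\sum_{|F|\le\kappa^\ell,\ c_W(F)>r}\widehat{\bar g}(F)^2=O(n^{-D}).
\]

\paragraph{Statement $\mathbf B(\eta)$.}
Let $C$ be a marking, let $Z$ and $W$ be disjoint bounded sets of vertices, and let $S$ be a bounded set of edges.
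Assume that $W\cap C=\emptyset$ and that all vertices of $Z\cap C$ have rate $\eta$.
Let $\Gamma\ge n^{-O(1)}$ be such that, in every run, at most a fraction $\Gamma$ of the maps $V\to V$ fixing $V\setminus W$ pointwise send all edges of $S$ to played edges.
Then the event
\[
\cE(Z,W,S):=\{\text{all of $Z$ and all of $S$ are played, and no vertex of $W$ is played}\}
\]
satisfies $[\cE(Z,W,S)]_{C,\eta}\prec\gamma^{|Z|}\Gamma$.

\medskip
We use two values of $\Gamma$.
If each edge of $S$ has an endpoint in $W$ that belongs to no other edge of $S$, then~\eqref{eq:budget} allows
\begin{equation}\label{eq:private}
\Gamma=(2\varphi)^{|S|}.
\end{equation}
If all edges of $S$ lie inside $W$, then~\eqref{eq:finner}, with an optimal fractional matching as exponents, allows
\begin{equation}\label{eq:inside}
\Gamma=O(\delta^{\nu^*(S)}).
\end{equation}

\subsection{From the Spectrum to Revealment}
\begin{lem}\label{lem:AB}
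The statement $\mathbf B(1)$ holds, and $\mathbf A(i+1)$ implies $\mathbf B(\eta_i)$.
If $\mathbf A(\ell)$ holds for some $\ell$ with $\kappa^\ell\ge n^2$, then $\mathbf B(0)$ holds.
\end{lem}
\begin{proof}
Let $\eta$ be the value in question, and let $g$ avoid $W$.
Consider $[g]_{C,\eta}$ on the vertex set $V\setminus C$, and include the set of edges with instruction $*$ in the auxiliary variable.
Its expected squared coefficient at $F$ is $(1-\eta)^{|F|}\,\E\widehat{\bar g}(F)^2$.
For $\eta=\eta_i$ and $|F|>\kappa^{i+1}$, the first factor is at most $e^{-\kappa}$.
Thus hypothesis~(a) of Proposition~\ref{prop:global} holds in all three cases.
Also, $\sE_Q[g]_{C,\eta}$ is the expectation of $g$ in a coarsening of $\cL(C+Q,1)$.
By~\eqref{eq:coarse} and the proposition, for $\lambda\ge n^{-O(1)}$,
\begin{equation}\label{eq:reduce}
[g]_{C+Q,1}\prec\lambda\ \text{ for all bounded }Q\subset V\setminus(C\cup W)
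\quad\Longrightarrow\quad[g]_{C,\eta}\prec\lambda.
\end{equation}
Note also that $\cL(C,\eta)$ is a coarsening of the law obtained by marking further vertices with rate $\eta$.
We may therefore add such vertices to $C$ when proving an upper bound.

\smallskip
\noindent\emph{Step~1: The case $S=W=\emptyset$.}
We induct on $|Z|$, simultaneously for all markings.
It suffices to treat, for each $w\in Z$, the event $g_w$ that all vertices of $Z':=Z\setminus\{w\}$ are played and that $w$ is played after them.
This event avoids $\{w\}$.

Before $w$ is played, an instruction $(w,b)$ acts as $*$.
So, if $w\in C$, removing it from the marking changes only boundedly many relevant instructions.
By~\eqref{eq:coarse}, we may assume that $w\notin C$, and also that $Z'\subset C$.
Define $g_z$ in the same way for other vertices $z$.
By~\eqref{eq:budget},
\[
\frac1n\sum_zg_z\le O(\gamma)\,\1_{\{Z'\text{ is played}\}}.
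\]
The law $\cL(C+Q,1)$ is a coarsening of $\cL(C+Q,\eta)$.
Hence Lemma~\ref{lem:exchange} and the induction hypothesis give $[g_w]_{C+Q,1}\prec\gamma^{|Z|}$.
Now apply~\eqref{eq:reduce} with the avoided set $\{w\}$.

\smallskip
\noindent\emph{Step~2: The general case.}
We may assume that $Z\subset C$.
The event $\cE(Z,W,S)$ avoids $W$, so by~\eqref{eq:reduce} it suffices to bound it under $\cL(C+Q,1)$.
There we drop the requirement that no vertex of $W$ is played.
Apply Lemma~\ref{lem:exchange} to the vertices of $W$ one after another, each time averaging over all images of that vertex in $V$.
The outcome obtained at the end is at most $\Gamma\1_{\{Z\text{ is played}\}}$, and Step~1 applies.
\end{proof}

\subsection{From Revealment to the Spectrum}
\begin{lem}\label{lem:BA}
Let $\ell\ge2$ be fixed.
If $\mathbf B(\eta_i)$ holds for all $0\le i\le\ell-2$, then $\mathbf A(\ell)$ holds.
\end{lem}
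\begin{proof}
Let $C$, $W$, $g$, and $D$ be as in $\mathbf A(\ell)$.

\smallskip
\noindent\emph{Step~1: A sampled estimate.}
Fix $r\ge1$, an index $i\le\ell-2$, and a bounded set $Q\subset V\setminus(C\cup W)$.
Let $J$ contain each edge disjoint from $C\cup Q$ independently with probability $\eta_i$.
We claim that, for large $n$,
\begin{equation}\label{eq:sample}
\sum_F\P\bigl(|F\cap J|\le4\kappa^2,\ c_W(F\cap J)>r\bigr)\,\E\widehat{\bar g}(F)^2\le\kappa^{3-2\sqrt r}.
\end{equation}
Condition on $J$ and on the instructions outside $J$.
By Parseval's identity, the left-hand side is the expectation of the sum in Proposition~\ref{prop:SS}, with $K=4\kappa^2$.

Let $\ba$ be an $r$-tuple of moves involving $v=v(\ba)$ vertices in total, none in $C\cup Q$.
Let $Z$ be its set of vertex moves.
Conditioning further on $X^\ba$ puts the instruction $(z,X^z_e)$ on each free edge $e$ from $z\in Z$ to a vertex outside $Z$, and puts $*$ on the free edges disjoint from $Z$.
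The only exceptions are the edge moves of $\ba$.
Let $C'$ be the marking obtained from $C+Q$ by adding $Z$ with rate $\eta_i$.
Then $\lambda_\ba$ is a probability in a coarsening of $\cL(C',\eta_i)$.
We show that
\begin{equation}\label{eq:lambda}
\lambda_\ba\prec\varphi^{v/3}.
\end{equation}

If $|Z|\ge v/3$, this is immediate from $\mathbf B(\eta_i)$ and $\gamma\le\varphi$.
Otherwise, choose a minimal set $S_0$ of edge moves of $\ba$ covering its vertices outside $Z$.
Then $|S_0|\ge v/3$.
By minimality, each edge of $S_0$ has an endpoint outside $Z$ lying in no other edge of $S_0$.
Select one such endpoint per edge, and split into cases according to which selected vertices are ever played.
In each case, apply $\mathbf B(\eta_i)$ with the played selected vertices, the unplayed selected vertices, and the edges of $S_0$ at the latter.
By~\eqref{eq:private}, each case contributes $\prec\varphi^{|S_0|}$.
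This proves~\eqref{eq:lambda}.

Take $\Lambda_\ba:=\varphi^{v(\ba)/4}$ for these tuples, and $\Lambda_\ba:=1$ for all others.
By~\eqref{eq:lambda} and a union bound, $\E\theta=n^{-\omega(1)}$.
If $\ba\sim S$ with $S\subset J$, then all vertices of $\ba$ are vertices of $S$.
Since the $r$ moves are distinct, $v(\ba)\ge\sqrt r$.
Therefore
\[
\sum_{\ba\sim S}\Lambda_\ba\le O(1)\sum_{\sqrt r\le v\le2r}(2K\varphi^{1/4})^v=O(\kappa^{-2\sqrt r}),
\]
and Proposition~\ref{prop:SS} gives~\eqref{eq:sample}.

\smallskip
\noindent\emph{Step~2: Choosing the scale.}
Choose constants $0=q_0<q_1<\dots<q_\ell$ so that $r_s:=q_{s+1}-q_s$ satisfies
\[
\kappa^{3-2\sqrt{r_s}}\le n^{-q_s-D}.
\]
Let $F$ be a graph on $V\setminus C$ with $|F|\le\kappa^\ell$ and $c_W(F)>q_\ell$.
Let $\ell_s$ be the least integer $j\ge2$ such that $|F-Q|\le\kappa^j$ for some $Q\subset V\setminus(C\cup W)$ with $|Q|\le q_s$.
Since $\ell\ge\ell_0\ge\dots\ge\ell_\ell\ge2$, there is $s<\ell$ with $\ell_s=\ell_{s+1}$.
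Take a set $Q$ attaining $\ell_s$, and sample $J$ with $i=\ell_s-2$.
By Markov's inequality, $|F\cap J|\le4\kappa^2$ with probability at least $3/4$.

If $i=0$, then $F\cap J=F-Q$, whose cover cost is at least $c_W(F)-q_s>r_s$.
If $i\ge1$, consider any $Z\subset V\setminus W$ with $|Z|\le r_s$.
Because $\ell_{s+1}=\ell_s$, the graph $F-(Q\cup Z)$ has more than $\kappa^{i+1}$ edges.
The probability that at most $r_s$ of them lie in $J$ is at most $e^{-\kappa/8}$.
A union bound over $Z$ shows that $c_W(F\cap J)>r_s$ with probability $1-o(1)$.

Thus every such $F$ receives weight at least $1/2$ in~\eqref{eq:sample} for some choice of $s$, $i$, and $Q$, with $r=r_s$ and $|Q|\le q_s$.
For each $s$ there are $O(n^{q_s})$ choices.
Summing~\eqref{eq:sample} over them proves $\mathbf A(\ell)$ with $r=q_\ell$.
\end{proof}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorem~\ref{thm:quenched}]
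Lemmas~\ref{lem:AB} and~\ref{lem:BA} give the chain
\[
\mathbf B(\eta_0)\Rightarrow\mathbf A(2)\Rightarrow\mathbf B(\eta_1)\Rightarrow\mathbf A(3)\Rightarrow\cdots.
\]
Since $\kappa$ is a fixed power of $n$, we reach $\mathbf B(0)$ after a bounded number of steps.

Let $S$ be a copy of $H$, and suppose that $S\subset A$.
Let $Z$ be the set of its vertices that are played, and let $W$ consist of the others.
Every edge of $S-Z$ must then have been played.
By $\mathbf B(0)$ with the empty marking and by~\eqref{eq:inside},
\[
\P(S\subset A\mid\omega)\prec\max_Z\gamma^{|Z|}\delta^{\nu^*(S-Z)}\le n^{\beta v(H)}\delta^{\nu^*(H)},
\]
where we used $\nu^*(S)\le|Z|+\nu^*(S-Z)$.
The left-hand side does not depend on $\beta$, which can be arbitrarily small.
Taking the maximum over the $n^{O(1)}$ copies proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
A random relabeling does not change $\Cov(f,g)$, so assume that the algorithm is symmetric.
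With $\bar g:=\E[g\mid\omega]$, we have $\Cov(f,g)=\Cov(f,\bar g)$.
It suffices to show that $\Var(\bar g)\le\delta n^{o(1)}$.

Let $J$ contain each edge independently with probability $\eta$.
Write $\E'$ and $\P'$ for conditioning on $J$ and on the bits outside $J$, and put $a_e:=\E'[g\chi_e]$ for $e\in J$.
Unqueried bits have conditional mean zero, and queried bits give orthogonal martingale increments.
Hence
\[
\sum_{e\in J}a_e^2=\E'\Bigl[g\sum_{e\in A\cap J}a_e\chi_e\Bigr]\le\Bigl(\sum_{e\in J}a_e^2\,\P'(e\in A)\Bigr)^{1/2},
\]
so that $\sum_ea_e^2\le\max_e\P'(e\in A)$.
Taking expectations and using Theorem~\ref{thm:quenched}, we obtain
\[
\sum_{F\ne\emptyset}|F|\,\eta(1-\eta)^{|F|-1}\,\widehat{\bar g}(F)^2\le\E\max_e\P(e\in A\mid\omega)\le\delta n^{o(1)}.
\]
For $\eta=2^{-i}$ and $2^{i-1}<|F|\le2^i$, the weight on the left is at least $1/6$.
Summing over $O(\log n)$ values of $i\ge0$ bounds the variance.
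\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:canonical}]
Symmetrize the algorithm, which preserves its probability of success.
Then let it query all edges at the $m$ vertices it outputs.
Since $\eps<1$, condition~\eqref{eq:standing} still holds.
Whenever a given tuple is output, a given matching with $m$ edges is queried.
By Theorem~\ref{thm:quenched}, the largest conditional probability of an output tuple given $\omega$ is $\prec\delta^m$.
Sum over $\cK(\omega)$ and take expectations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:query}]
Suppose that~(1) fails for every $a>0$.
Then, along a sequence of values of $n$, there are counterexamples with $\pi=n^{-o(1)}$ whose error is smaller than $\min\{\P(f=0),\P(f=1)\}$ by at least $n^{-o(1)}$.
Truncate the algorithm after $n^{2-\eps/2}$ queries.
This changes its error by $O(n^{-\eps/2})$.
Its output $g\in\{0,1\}$ satisfies
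\begin{align*}
\P(f\ne g)&=\E f\,(1-\E g)+\E g\,(1-\E f)-2\Cov(f,g)\\
&\ge\min\{\P(f=0),\P(f=1)\}-n^{-\eps/4+o(1)}
\end{align*}
by Theorem~\ref{thm:cov}, a contradiction.
Statement~(2) follows from~(1), because $1/2-n^{-a}>1/3$ for large $n$.
\end{proof}

\section{Discussion}\label{sec:discussion}
In a dense random graph, adaptivity improves neither the quenched revealment nor the correlation with an invariant by more than a subpolynomial factor.
The following questions are not answered by our argument.
\begin{enumerate}
\item By Corollary~\ref{cor:query} and~\cite{FKW}, Yao's conjecture holds up to $n^{o(1)}$ when the threshold satisfies $\pi=n^{-o(1)}$ or $\pi\le n^{-1+o(1)}$.
The range $\pi=n^{-a}$ with fixed $a\in(0,1)$ remains open.
Our proof loses a factor $1/\pi$ for each prescribed edge, and the number of such edges grows rapidly along the induction.
\item We have assumed that $\delta$ is polynomially small.
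How slowly may $\delta$ tend to zero while every invariant remains asymptotically uncorrelated with the output?
\item Lemma~\ref{lem:exchange} relies on the fact that boundedly many rows divide the vertices into boundedly many classes.
In a random $3$-uniform hypergraph, the link of a single vertex already has no nontrivial symmetry with high probability.
What is the correct analogue of Theorem~\ref{thm:quenched} there?
\end{enumerate}

\end{document}
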